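\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}
\newtheorem*{notat}{Notation}

\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Right Engel elements of compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Compact group, pro-$p$ group, right Engel element, upper central series, Lie ring, coprime automorphism}
\subjclass{Primary 20F45; secondary 20E18, 20F40, 22C05}

\begin{abstract}
Suppose that $G$ is a compact Hausdorff group with finitely many topological generators, and let $g$ be a right Engel element of $G$. It is proved that $g$ lies in a finite term of the upper central series of $G$. Hence the right Engel elements of an arbitrary compact group form a subgroup. The main step is to show that a closed subgroup of a finitely generated pro-$p$ group is open if it contains a positive power of every element. A quantitative version is obtained for bounded right Engel elements of residually finite groups.
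\end{abstract}

\maketitle

\section{Introduction}

Suppose that $g$ is a \emph{right Engel element} of a group $G$. This means that for every $x\in G$ there is a positive integer $n=n(x)$ such that
$$
[g,{}_nx]=[g,\underbrace{x,\dots ,x}_{n}]=1 .
$$
If one number $n$ serves for all $x$, then $g$ is called \emph{right $n$-Engel}, or \emph{bounded right Engel}. The obvious examples are the elements of the terms $\zeta_k(G)$ of the upper central series. Baer \cite{baer} proved that a finite group has no others. The right Engel elements also coincide with the hypercentre in linear groups (Gruenberg \cite{gru}) and in finitely generated soluble groups (Brookes \cite{bro}). In general it is not even clear from the definition that a product of two right Engel elements is right Engel; see the survey \cite{abd}.

Now let $G$ be compact. When \emph{all} elements of $G$ are right Engel, $G$ is locally nilpotent. This is due to Wilson and Zelmanov \cite{wz} for profinite groups and to Medvedev \cite{med} in general. Later results weaken the hypothesis but retain a condition on the whole group. Shumyatsky, Tortora, and Tota \cite{stt} showed that in a residually finite group satisfying a law the right Engel elements belong to the Hirsch--Plotkin radical. Acciarri, Khukhro, and Shumyatsky \cite{aks} proved that a profinite group is locally nilpotent if it has a coprime automorphism of prime order whose fixed points are right Engel. Very recently Machado and Shumyatsky \cite{ms} extended this to automorphisms of composite order, assuming in addition that the fixed points of all non-trivial powers of the automorphism are left Engel. In both \cite{aks} and \cite{ms} the automorphism is used twice. It makes the quotient by a normal closure of right Engel elements nilpotent, and it provides a polynomial identity for an associated Lie algebra.

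As far as we know, it has remained open whether Baer's theorem holds for a single right Engel element of a finitely generated profinite group, and whether the right Engel elements of a profinite group form a subgroup. We answer both questions, for all compact groups.

\begin{theorem}\label{t1}
Let $G$ be a compact Hausdorff group that is topologically generated by finitely many elements. An element of $G$ is right Engel if and only if it belongs to $\zeta_k(G)$ for some positive integer $k$.
\end{theorem}

Applied to the generators of an Engel group, this gives the theorems of Wilson--Zelmanov and Medvedev. Without finite generation we have the following.

\begin{corollary}\label{c1}
The right Engel elements of a compact Hausdorff group $G$ form a subgroup. An element $g$ belongs to this subgroup if and only if $\langle g,x\rangle$ is nilpotent for every $x\in G$.
\end{corollary}

For bounded right Engel elements, residual finiteness is enough and the conclusion is quantitative.

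\begin{theorem}\label{t2}
There is a function $k(d,n)$ such that every right $n$-Engel element of a $d$-generator residually finite group $G$ belongs to $\zeta_{k(d,n)}(G)$. Consequently, the bounded right Engel elements of any residually finite group form a subgroup.
\end{theorem}

Bounds of this kind were known for normal subgroups consisting entirely of right $n$-Engel elements; see Shalev \cite{sha} and Crosby and Traustason \cite{ct}.

Theorem~\ref{t1} also applies to coprime groups of automorphisms, with no restriction on their structure.

\begin{corollary}\label{c2}
Suppose that a finitely generated profinite group $G$ admits a finite group $A$ of coprime automorphisms such that all elements of $C_G(A)$ are right Engel in $G$. Then there is $k$ such that $C_G(A)\leqslant \zeta_k(G)$ and $A$ acts on $G/\zeta_k(G)$ without non-trivial fixed points.
\end{corollary}

This reduces the theorems of \cite{aks} and \cite{ms} to their fixed-point-free cases. For example, if $|A|$ is a prime, then $G$ is nilpotent by the theorems of Thompson \cite{tho} and Higman \cite{hig}. If $A$ is cyclic of order $4$, then $G$ is soluble by the theorem of Kov\'acs \cite{kov}.

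The difficulty in Theorem~\ref{t1} is that nothing is known about the quotient of $G$ by the normal closure $N$ of the Engel element; it may well be free. One has to show nevertheless that $N$ is finitely generated. For pro-$p$ groups we deduce this from the next theorem, which we state separately because it does not involve Engel conditions.

\begin{theorem}\label{t3}
Let $H$ be a closed subgroup of a finitely generated pro-$p$ group $G$. If every element of $G$ has a positive power in $H$, then $H$ is open.
\end{theorem}

For normal $H$ this is Zelmanov's theorem \cite{ze92} on periodic pro-$p$ groups, and our proof is a reduction to that case. The obstacle is that an element all of whose orbits on the cosets of $H$ are finite may still act as a permutation of infinite order. From such an element we construct a second action of the group, in which there are elements of arbitrarily small support. This turns out to be incompatible with a coset identity provided by the Baire category theorem.

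In \S\,\ref{s-prelim} we fix notation and state the results that we quote. In \S\,\ref{s-lie} we use associated Lie rings to treat pro-$p$ groups generated by finitely many right Engel elements, and right $n$-Engel elements of $p$-groups for large $p$. Theorem~\ref{t3} and the pro-$p$ case of Theorem~\ref{t1} are proved in \S\,\ref{s-prop}. In \S\,\ref{s-compact} we pass to profinite and then to compact groups, and derive the remaining statements.

\section{Preliminaries}\label{s-prelim}

We write $[x,y]=x^{-1}y^{-1}xy$, and simple commutators $[x_1,\dots ,x_k]$ are left-normed, both in groups and in Lie rings. Thus $g\in\zeta_k(G)$ exactly when $[g,y_1,\dots ,y_k]=1$ for all $y_i\in G$. An element $h$ is \emph{left Engel} if for every $x$ we have $[x,{}_nh]=1$ for some $n$. For a normal subgroup $N$ we put $[N,{}_0G]=N$ and $[N,{}_{k+1}G]=[[N,{}_kG],G]$. The Three Subgroup Lemma gives
\begin{equation}\label{e-three}
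\big[[N,{}_kG],\gamma_j(G)\big]\leqslant [N,{}_{k+j}G].
\end{equation}

Compact groups are assumed to be Hausdorff. In a topological group, generation is understood topologically unless stated otherwise. In particular, normal closures, commutator subgroups, and the terms $\gamma_j(G)$ of the lower central series are closed. The subgroups $\zeta_k(G)$ are closed automatically. Standard facts on profinite groups can be found in \cite{wil}, and on compact groups in \cite{hm}. We often use the Baire category theorem in the following form. If a profinite group is a countable union of closed sets, then one of them contains a coset of an open normal subgroup.

\begin{theorem}\label{t-baer}
{\rm (a) (Baer \cite{baer}.)} Every right Engel element of a finite group belongs to the hypercentre.

{\rm (b) (Heineken \cite{hei}.)} In any group, the inverse of a right Engel element is left Engel.
\end{theorem}

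We need two theorems of Zelmanov.

\begin{theorem}[\cite{ze92}]\label{t-per}
A finitely generated pro-$p$ group in which every element has finite order is finite.
\end{theorem}

For an element $y$ of a Lie ring, $\ad y$ denotes the map $z\mapsto [z,y]$. The element $y$ is \emph{ad-nilpotent} if some power of this map is zero.

\begin{theorem}[\cite{ze17}]\label{t-lie}
Let $L$ be a Lie algebra over a field that satisfies a non-trivial polynomial identity. If $L$ is generated by a finite set such that all its elements and all commutators in them are ad-nilpotent, then $L$ is nilpotent.
\end{theorem}

The \emph{associated Lie ring} of a group $G$ is $L(G)=\bigoplus_{j\geqslant 1}L_j$, where $L_j=\gamma_j(G)/\gamma_{j+1}(G)$ and the product is induced by group commutators. If $G$ is a finitely generated pro-$p$ group, then $L_j$ is spanned as a $\mathbb Z_p$-module by the finitely many simple commutators of weight $j$ in the images of the generators.

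\begin{notat}
For elements of an associative ring we put
$$
S_n(y_1,\dots ,y_n)=\sum_{\sigma}y_{\sigma(1)}\cdots y_{\sigma(n)},
$$
where $\sigma$ runs over all permutations of $1,\dots ,n$.
\end{notat}

\begin{lemma}\label{l-sub}
Let $M$ be a right module over a Lie ring $L$, and let $J$ be an ideal of $L$. The elements $m\in M$ such that $mS_n(y_1,\dots ,y_n)=0$ for all $y_i\in J$ form a submodule.
\end{lemma}

\begin{proof}
For $z\in L$ we have
$$
mzS_n(y_1,\dots ,y_n)=mS_n(y_1,\dots ,y_n)z+\sum_{i=1}^n mS_n(y_1,\dots ,[z,y_i],\dots ,y_n),
$$
and $[z,y_i]\in J$.
\end{proof}

The last lemma of this section is a form of P.~Hall's nilpotency criterion \cite{hall}.

\begin{lemma}\label{l-hall}
Let $N$ be a closed nilpotent normal subgroup of a compact group $G$. If $[N,{}_mG]\leqslant\gamma_2(N)$ for some $m$, then $N\leqslant\zeta_k(G)$ for some $k$.
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of the abstract group ring $\mathbb ZG$. The module $A=N/\gamma_2(N)$ is annihilated by $I^m$, and hence the abstract tensor power $A^{\otimes j}$ is annihilated by $I^{jm}$. Taking commutators gives a $G$-homomorphism from $A^{\otimes j}$ onto a dense subgroup of $\gamma_j(N)/\gamma_{j+1}(N)$. By continuity, $I^{jm}$ annihilates this factor. Only finitely many of these factors are non-trivial.
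\end{proof}

\section{Lie rings}\label{s-lie}

We begin by linearizing an Engel condition that holds on a coset. The method is the usual one, going back to Higman; for coset identities it was used in \cite{wz}.

\begin{lemma}\label{l-lin}
Let $G$ be a nilpotent group, $U$ a subgroup, and $g,a$ elements such that $[g,{}_nx]=1$ for all $x\in aU$. Let $N$ be the normal closure of $g$. If $u_i\in U\cap\gamma_{j_i}(G)$ for $i=1,\dots ,n$ and $j=j_1+\dots +j_n$, then
$$
\prod_\sigma [g,u_{\sigma(1)},\dots ,u_{\sigma(n)}]\in [N,{}_{j+1}G],
$$
where the product is taken over all permutations $\sigma$ in any order.
\end{lemma}

\begin{proof}
Let $F$ be the free group on $z,t_0,t_1,\dots ,t_n$. For $i=0,\dots ,n$, let $\delta_i$ be the endomorphism that sends $t_i$ to $1$ and fixes the other generators. These endomorphisms are commuting idempotents. Put
$$
w_0=[t_0,{}_n\,zt_1\cdots t_n],\qquad w_i=w_{i-1}\,\delta_i(w_{i-1})^{-1}\quad (1\leqslant i\leqslant n).
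$$
By induction, $w_i$ lies in $\gamma_{n+1}(F)$ and in the kernels of $\delta_0,\dots ,\delta_i$. Also by induction, $w_i$ takes the value $1$ whenever we substitute $a$ for $z$, $g$ for $t_0$, and any elements of $U$ for $t_1,\dots ,t_n$.

Modulo $\gamma_{n+2}(F)$, the word $w_0$ is the product of all commutators $[t_0,s_1,\dots ,s_n]$ with $s_l\in\{z,t_1,\dots ,t_n\}$. The passage from $w_{i-1}$ to $w_i$ deletes the factors that do not involve $t_i$. Therefore, if
$$
\pi=\prod_\sigma[t_0,t_{\sigma(1)},\dots ,t_{\sigma(n)}],
$$
then $\pi^{-1}w_n\in\gamma_{n+2}(F)\cap D$, where $D=\bigcap_{i=0}^n\ker\delta_i$.

Call a simple commutator in the generators \emph{full} if it involves each of $t_0,\dots ,t_n$. Full commutators belong to $D$. On the abelian group $\gamma_k(F)/\gamma_{k+1}(F)$, the operator $\prod_{i=0}^n(1-\delta_i)$ fixes the images of elements of $D$ and annihilates the simple commutators that are not full. Hence every element of $\gamma_k(F)\cap D$ is a product of powers of full commutators of weight $k$ and an element of $\gamma_{k+1}(F)\cap D$. We apply this to $\pi^{-1}w_n$ repeatedly, until $k$ exceeds the class of $G$.

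Now substitute $a,g,u_1,\dots ,u_n$ for $z,t_0,t_1,\dots ,t_n$. The value of $\pi$ becomes a product of powers of values of full commutators of weight at least $n+2$. Such a commutator has entries $g,u_1,\dots ,u_n$ and at least one further entry. By \eqref{e-three} its value belongs to $[N,{}_{j+1}G]$.
\end{proof}

The proof of the next proposition follows the scheme of \cite{wz,stt,aks}, and the verification of ad-nilpotency is the one in \cite{aks}. The polynomial identity is obtained from the generators themselves.

\begin{proposition}\label{p-gen}
A pro-$p$ group $N$ generated by finitely many right Engel elements $g_1,\dots ,g_m$ is nilpotent.
\end{proposition}

\begin{proof}
The closed sets $\{x\in N\mid [g_i,{}_nx]=1\text{ for all }i\}$, for $n=1,2,\dots$, cover $N$. We fix $n$ for which this set contains a coset $aU$ of an open normal subgroup. We also choose $s$ such that $\gamma_s(N)\leqslant U$.

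The $\mathbb F_p$-algebra $\bar L=L(N)/pL(N)$ is generated by the images $\bar g_i$ of the $g_i$ in its component of degree $1$. Let $J$ be the sum of its components of degree at least $s$. For $u_l\in\gamma_{j_l}(N)$ with $j_l\geqslant s$, Lemma~\ref{l-lin} applied in all finite quotients of $N$ gives
$$
\prod_\sigma[g_i,u_{\sigma(1)},\dots ,u_{\sigma(n)}]\in\gamma_{j_1+\dots +j_n+2}(N).
$$
Hence the equation
\begin{equation}\label{e-eng}
\sum_\sigma [z,y_{\sigma(1)},\dots ,y_{\sigma(n)}]=0\qquad\text{for all }y_1,\dots ,y_n\in J
\end{equation}
holds for $z=\bar g_1,\dots ,\bar g_m$. By Lemma~\ref{l-sub}, applied to the adjoint module, it holds for all $z\in\bar L$.

Replacing the $y_l$ in \eqref{e-eng} by simple commutators of weight $s$ in disjoint sets of variables, we obtain a polynomial identity of $\bar L$. It is non-trivial, since in its associative expansion the product of all the variables in their natural order has coefficient $1$.

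Let $y$ be one of the $\bar g_i$ or a commutator in them, and let $x$ be the corresponding group element. Choose a power $q$ of $p$ such that $[g_i,{}_qx]=1$ for all $i$. Then $(\ad y)^q$ annihilates all the $\bar g_i$. In characteristic $p$ this map is a derivation, so it annihilates $\bar L$.

By Theorem~\ref{t-lie} the algebra $\bar L$ is nilpotent. Thus $L_c=pL_c$ for some component $L_c=\gamma_c(N)/\gamma_{c+1}(N)$ of $L(N)$. Since $L_c$ is a finitely generated $\mathbb Z_p$-module, it is zero. Then $\gamma_c(N)=\gamma_{c+1}(N)$, and in a pro-$p$ group this forces $\gamma_c(N)=1$.
\end{proof}

To deal with infinitely many primes at once we need a bound that does not depend on $p$.

\begin{proposition}\label{p-large}
For any positive integers $d,n$ there are positive integers $c,e$ with the following property. If $p$ does not divide $e$, then every right $n$-Engel element of a $d$-generator pro-$p$ group $P$ belongs to $\zeta_c(P)$.
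\end{proposition}

\begin{proof}
Let $R$ be the quotient of the free associative ring $\mathbb Z\langle t_1,\dots ,t_d\rangle$ by the ideal generated by all $S_n(y_1,\dots ,y_n)$, where the $y_i$ are Lie monomials in $t_1,\dots ,t_d$. This ring is graded by degree, $R=\bigoplus_{k\geqslant 0}R_k$, and each $R_k$ is a finitely generated abelian group.

Let $\Lambda$ be the Lie $\mathbb Q$-algebra generated by the $t_i$ in $R\otimes\mathbb Q$. For $y\in\Lambda$ we have $n!\,y^n=S_n(y,\dots ,y)=0$, and hence $(\ad y)^{2n-1}=0$. By Theorem~\ref{t-lie} the algebra $\Lambda$ is nilpotent and therefore finite-dimensional. Then $R\otimes\mathbb Q$ is finite-dimensional too, being spanned by the ordered monomials in a basis of $\Lambda$ with exponents less than $n$. So $R_c$ is finite for some $c\geqslant 1$. We put $e=|R_c|$.

Suppose that $p\nmid e$ and that $g$ is a right $n$-Engel element of $P$. We may assume that $P$ is finite. Let $N$ be the normal closure of $g$, and put
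$$
N_k=[N,{}_kP],\qquad M_k=N_k/N_{k+1},\qquad M=\bigoplus_{k\geqslant 0}M_k .
$$
Group commutators make $M$ a right $L(P)$-module. Indeed, \eqref{e-three} implies that $\gamma_k(N\rtimes P)=N_{k-1}\rtimes\gamma_k(P)$, so $M$ is an ideal of $L(N\rtimes P)$ with complement $L(P)$. This module is generated by the image $v\in M_0$ of $g$.

Lemma~\ref{l-lin} with $U=P$ shows that $vS_n(y_1,\dots ,y_n)=0$ for all $y_i\in L(P)$. By Lemma~\ref{l-sub} these operators annihilate all of $M$. Hence $M$ becomes an $R$-module when the $t_i$ act as the images of the generators of $P$. Now $M_c=vR_c$ is a $p$-group annihilated by $e$, so $M_c=0$. Thus $N_c=[N_c,P]$, which gives $N_c=1$ and $g\in\zeta_c(P)$.
\end{proof}

\section{Pro-$p$ groups}\label{s-prop}

In this section groups act on the right, and spaces of right cosets carry the quotient topology. The \emph{support} $\supp(s)$ of an element $s$ in a given action is the set of points that it moves. This set is open and $s$-invariant.

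It is well known that elements of small support are an obstruction to laws; see Ab\'ert \cite{abe}. We need the following simple instance of this principle.

\begin{lemma}\label{l-small}
Let a group $G$ act by homeomorphisms on a non-empty Hausdorff space $Y$, and let $U$ be a normal subgroup of $G$. Suppose that for every non-empty open set $\Omega\subseteq Y$ there is $s\in U$ with $\varnothing\ne\supp(s)\subseteq\Omega$. Then there is no coset $aU$ on which an identity $x^e=1$ with $e\geqslant 1$ holds.
\end{lemma}

\begin{proof}
Suppose that there is such a coset. Choose $b\in aU$ and $y\in Y$ for which the length $k$ of the $\langle b\rangle$-orbit of $y$ is as large as possible. Let $\Omega$ be an open neighbourhood of $y$ such that $\Omega,\Omega b,\dots ,\Omega b^{k-1}$ are pairwise disjoint. The orbit of any point of $\Omega$ has length at least $k$, hence exactly $k$. So $b^k$ fixes $\Omega$ pointwise.

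Take $s\in U$ with non-empty support contained in $\Omega$, and let $z\in\supp(s)$. Then $zs\in\Omega$, and $z(sb)^i=zsb^i$ for $1\leqslant i\leqslant k$. For $i<k$ this point is outside $\Omega$, and for $i=k$ it equals $zs\ne z$. Thus the element $sb\in aU$ has an orbit longer than $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
We are given a finitely generated pro-$p$ group $G$ and a closed subgroup $H$ containing a positive power of each element. Suppose that $H$ has infinite index. We first make two reductions.

The closed sets $\{x\in G\mid x^e\in H\}$, for $e=1,2,\dots$, cover $G$. Fix $e$ for which this set contains a coset $aU$ of an open normal subgroup. The subgroup $U\langle a\rangle$ is open and therefore finitely generated, and its intersection with $H$ has infinite index in it. We replace $G$ by $U\langle a\rangle$ and $H$ by this intersection. Now $G/U$ is cyclic, so the coset $aU$ is invariant under conjugation. Hence the $e$-th powers of its elements lie in the normal core of $H$.

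Next, $H$ is contained in a subgroup that is maximal among the closed subgroups of infinite index. To apply Zorn's lemma, let $K$ be the closure of the union of a chain of such subgroups $H_\lambda$. If $K$ were open, then it would be finitely generated, and its Frattini subgroup $\Phi(K)$ would be open. We would then have $H_\lambda\Phi(K)=K$ for some $\lambda$, and so $H_\lambda=K$, which is impossible.

We replace $H$ by such a maximal subgroup and factor out its normal core. Keeping the same notation, we have an infinite finitely generated pro-$p$ group $G$ acting faithfully on the profinite space $X=H\backslash G$, with the following properties:
\begin{itemize}
\item[(i)] $x^e=1$ for all $x\in aU$, where $U$ is an open normal subgroup;
\item[(ii)] every non-trivial closed normal subgroup of $G$ has open orbits on $X$;
\item[(iii)] for every $x\in G$, each point of $X$ is fixed by a positive power of $x$.
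\end{itemize}
Here (ii) holds because such a subgroup $K$ is not contained in $H$, so that $HK$ is open by maximality. Property (iii) is the hypothesis applied to the conjugates of $x$.

For an open set $W\subseteq X$, let $R(W)$ be the set of elements of $G$ whose support is contained in $W$. It is the pointwise stabilizer of $X\setminus W$, and so is a closed subgroup. Clearly,
\begin{equation}\label{e-rigid}
R(W)^g=R(Wg)\qquad\text{and}\qquad R(W)\cap R(W')=R(W\cap W').
\end{equation}

\begin{definition*}
A closed set $Z\subseteq X$ is a \emph{carrier} if $R(W)\ne1$ for every open set $W$ containing $Z$.
\end{definition*}

Carriers are non-empty, since the action is faithful. The image of a carrier under an element of $G$ is a carrier.

\begin{lemma}\label{l-carrier}
There is a nowhere dense carrier that is minimal among all carriers.
\end{lemma}

\begin{proof}
By Theorem~\ref{t-per} the group $G$ has an element $x$ of infinite order. The closures of the sets $\supp(x^{k!})$, for $k=1,2,\dots$, form a descending chain. Let $Z_0$ be their intersection. By compactness every open set containing $Z_0$ contains one of them, so $Z_0$ is a carrier.

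By (iii), any non-empty open set $O$ is covered by the fixed-point sets of the elements $x^{k!}$. By the Baire category theorem one of these closed sets has an interior point in $O$, and this point is not in $Z_0$. Thus $Z_0$ is nowhere dense.

The intersection of a chain of carriers is a carrier, because an open set containing the intersection contains a member of the chain. By Zorn's lemma $Z_0$ contains a minimal carrier.
\end{proof}

We fix a carrier $Z$ given by this lemma. Every translate $Zg$ is also a nowhere dense minimal carrier. We shall use two consequences of compactness.

\begin{itemize}
\item[(A)] If $T,T'\subseteq X$ are closed, then every open set containing $T\cap T'$ contains $W\cap W'$ for some clopen sets $W\supseteq T$ and $W'\supseteq T'$.
\item[(B)] If $T\subseteq X$ is closed and nowhere dense and $V$ is an open subgroup of $G$, then $R(W)\leqslant V$ for some clopen set $W\supseteq T$.
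\end{itemize}
Statement (A) holds because a closed subset of $X$ is the intersection of the clopen sets containing it. For (B), an element lying in all these subgroups $R(W)$ has open support contained in $T$, and so is trivial. The $R(W)$ therefore form a directed family of closed subgroups with trivial intersection, and one of them lies in $V$.

The setwise stabilizer $S$ of $Z$ is a closed subgroup. We now consider the action of $G$ on $Y=S\backslash G$, and identify the point $Sg$ with the translate $Zg$. The kernel of this action is a closed normal subgroup that leaves invariant the non-empty nowhere dense set $Z$. By (ii) it is trivial, so $G$ acts faithfully on $Y$.

\begin{lemma}\label{l-fix}
For every translate $Z'\ne Z$ there are an open subgroup $V$ and a clopen set $W_1\supseteq Z$ such that $R(W_1)$ fixes all the points $Z'v$ of $Y$, where $v\in V$.
\end{lemma}

\begin{proof}
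Since $Z$ and $Z'$ are distinct minimal carriers, $Z\cap Z'$ is not a carrier. By (A) and \eqref{e-rigid} there are clopen sets $W\supseteq Z$ and $W'\supseteq Z'$ with $R(W)\cap R(W')=1$. Clopen subsets of $X$ have open stabilizers, so some open subgroup $V$ leaves both $W$ and $W'$ invariant. Then $R(W)\cap V$ and $R(W')\cap V$ are normal subgroups of $V$ with trivial intersection, whence
\begin{equation}\label{e-comm}
[R(W)\cap V,\;R(W')\cap V]=1.
\end{equation}
Using (B), choose a clopen set $W_1$ such that $Z\subseteq W_1\subseteq W$ and $R(W_1)\leqslant V$.

Let $s\in R(W_1)$, and let $T=Z'v$ with $v\in V$, so that $T\subseteq W'$. By (B), every sufficiently small clopen set $W_2\supseteq T$ satisfies $R(W_2)\leqslant R(W')\cap V$. For such $W_2$ the element $s$ centralizes $R(W_2)$ by \eqref{e-comm}. Therefore
$$
R(W_2\cap W_2s)=R(W_2)\cap R(W_2)^s=R(W_2)\ne 1 .
$$
By (A), every open set containing $T\cap Ts$ contains one of these sets $W_2\cap W_2s$. Hence $T\cap Ts$ is a carrier. Since $T$ and $Ts$ are minimal carriers, we obtain $Ts=T$.
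\end{proof}

We can now finish the proof of the theorem. Let $\Omega$ be an open neighbourhood of the point $Z$ in $Y$. The orbits $\{Z'v\mid v\in V\}$ in Lemma~\ref{l-fix} are open in $Y$, so finitely many of them cover the compact set $Y\setminus\Omega$. Choose a clopen set $W^*\supseteq Z$ contained in all the corresponding sets $W_1$. By (B) we may also require that $R(W^*)\leqslant U$. Since $Z$ is a carrier, $R(W^*)$ has a non-trivial element. Its support in $Y$ is contained in $\Omega$, and is non-empty because the action on $Y$ is faithful.

As $G$ is transitive on $Y$ and $U$ is normal, such an element of $U$ exists for every non-empty open set $\Omega\subseteq Y$. By Lemma~\ref{l-small} this contradicts (i).
\end{proof}

\begin{proposition}\label{p-prop}
Every right Engel element $g$ of a finitely generated pro-$p$ group $G$ belongs to $\zeta_k(G)$ for some $k$.
\end{proposition}

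\begin{proof}
Let $N$ be the normal closure of $g$, and let $v$ be the image of $g$ in the elementary abelian group $N/\Phi(N)$, written additively. For any $x\in G$ there is a power $q$ of $p$ such that $[g,{}_qx]=1$. Then
$$
v(x^q-1)=v(x-1)^q=0 .
$$
Thus the stabilizer of $v$, which is a closed subgroup, contains a positive power of every element of $G$. By Theorem~\ref{t3} it is open. So $v$ has only finitely many conjugates, and they generate $N/\Phi(N)$. Consequently $N$ is generated by finitely many conjugates of $g$. By Proposition~\ref{p-gen} it is nilpotent.

The images of these conjugates span $A=N/\gamma_2(N)$ as a $\mathbb Z_p$-module, so every element of $G$ acts unipotently on $A$. By Kolchin's theorem a group of unipotent matrices is unitriangular in a suitable basis. Applying this to $A\otimes_{\mathbb Z_p}\mathbb Q_p$, we find that some $[A,{}_rG]$ lies in the torsion subgroup of $A$. The latter is a finite $p$-group on which $G$ induces a $p$-group of automorphisms. Hence $[A,{}_mG]=0$ for some $m$, and Lemma~\ref{l-hall} applies.
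\end{proof}

\section{Compact groups}\label{s-compact}

We first separate the primes.

\begin{lemma}\label{l-primes}
Let $g$ be a right Engel element of a $d$-generator profinite group $G$. Then the normal closure $N$ of $g$ is the Cartesian product of its Sylow subgroups $N_{(p)}$. Let $g_p$ be the component of $g$ in $N_{(p)}$, and put $C_p=C_G(N_{(p)})$.

{\rm (a)} If $[g,{}_nx]=1$, then $[g_p,{}_ny]=1$ for all $y\in xC_p$.

{\rm (b)} There is a pro-$p$ subgroup $P_p$, generated by $g_p$ and $d$ further elements, such that $G=P_pC_p$.

{\rm (c)} If $g_p\in\zeta_k(P_p)$ for all $p$, then $g\in\zeta_k(G)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{t-baer}(a), the image of $N$ in any finite quotient of $G$ lies in the hypercentre. This image is therefore nilpotent, and its Sylow $p$-subgroup is centralized by all $p'$-elements. It follows that $N$ is pronilpotent and that $G/C_p$ is a pro-$p$ group.

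The projection $N\to N_{(p)}$ commutes with conjugation by $G$. So the $p$-component of $[g,y_1,\dots ,y_k]$ is $[g_p,y_1,\dots ,y_k]$, which depends only on the cosets $y_iC_p$. This proves (a).

A Sylow $p$-subgroup of $G$ contains $g_p$ and maps onto $G/C_p$. We choose in it $d$ elements whose images generate $G/C_p$, and this gives (b). For (c), the $y_i$ in $[g_p,y_1,\dots ,y_k]$ can be taken in $P_p$ by (b), so all components of $[g,y_1,\dots ,y_k]$ are trivial.
\end{proof}

\begin{proposition}\label{p-prof}
Every right Engel element $g$ of a finitely generated profinite group $G$ belongs to $\zeta_k(G)$ for some $k$.
\end{proposition}

\begin{proof}
We use the notation of Lemma~\ref{l-primes}. By the Baire category theorem there are $n$ and a coset $aU$ of an open normal subgroup such that $[g,{}_nx]=1$ for all $x\in aU$. Let $c,e$ be the numbers given by Proposition~\ref{p-large} for $d+1$ and $n$.

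Suppose that $p$ does not divide $e|G:U|$. Since $G/C_p$ is a pro-$p$ group, we have $G=UC_p$, so every coset of $C_p$ meets $aU$. By Lemma~\ref{l-primes}(a) the element $g_p$ is right $n$-Engel, and hence $g_p\in\zeta_c(P_p)$.

For each of the finitely many remaining primes, $g_p$ is right Engel in $P_p$. By Proposition~\ref{p-prop} it lies in a finite term of the upper central series of $P_p$. Thus one number $k$ serves for all $p$, and we conclude by Lemma~\ref{l-primes}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Elements of $\zeta_k(G)$ are obviously right Engel. Conversely, let $g$ be a right Engel element of a finitely generated compact group $G$, and let $N$ be its normal closure. Let $G_0$ be the identity component of $G$. Then $P=G/G_0$ is a profinite group with finitely many generators $x_1,\dots ,x_d$.

We claim that $g$ centralizes $G_0$. Since $G$ is an inverse limit of compact Lie groups, it suffices to check this when $G$ is a Lie group. By Theorem~\ref{t-baer}(b) and the Baire category theorem, for some $n$ the analytic map $x\mapsto[x,{}_ng^{-1}]$ is trivial on a non-empty open subset of $G_0$. It is then trivial on all of $G_0$. Its differential at the identity is $(\Ad g-1)^n$, so $\Ad g$ is unipotent. But $\Ad g$ preserves an inner product. Hence $\Ad g=1$, and the claim follows.

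Thus $N$ centralizes $G_0$. By Proposition~\ref{p-prof} the image of $N$ in $P$ is nilpotent. Since $N\cap G_0$ is central in $N$, the group $N$ is nilpotent. The group $P$ acts continuously on the compact abelian group $A=N/\gamma_2(N)$, which we write additively. In view of Lemma~\ref{l-hall}, it remains to prove that $[A,{}_mP]=0$ for some $m$.

Let $v$ be the image of $g$ in $A$, and let $B$ be the closed submodule generated by the elements $v(x_i-1)$. The image of $v$ in $A/B$ is fixed by $P$ and generates $A/B$, so $[A,P]\leqslant B$.

We show that $B$ is profinite. Let $\chi$ be a character of $A$. Since $P$ is compact and the dual group of $A$ is discrete, the $P$-orbit of $\chi$ is finite. Let $K$ be the intersection of the kernels of the characters in this orbit. Then $P$ acts on $A/K$ through a finite group. The conjugates of $v+K$ therefore generate, as an abstract group, a finitely generated abelian group $E$. Every element of $P$ acts on $E$ unipotently and with finite order, and so acts trivially modulo the finite torsion subgroup $T$ of $E$. The preimage of $T$ in $A$ is a closed submodule containing all the $v(x_i-1)$, and hence it contains $B$. Thus $\chi(B)$ is finite. Since characters separate points, $B$ embeds in a product of finite groups, as required.

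The semidirect product $B\rtimes P$ is now a profinite group generated by the elements $x_i$ and $v(x_i-1)$. For any $x\in P$, a sufficiently high power of $x-1$ annihilates both $v$ and $vx_i$, since these are images of right Engel elements. So each $v(x_i-1)$ is right Engel in $B\rtimes P$. By Proposition~\ref{p-prof} all these elements lie in some $\zeta_r(B\rtimes P)$, and then so does $B$. We obtain $[A,{}_{r+1}P]=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
Let $g,h$ be right Engel elements of $G$, and let $x\in G$. By Theorem~\ref{t1}, both $g$ and $h$ lie in $\zeta_k(\langle g,h,x\rangle)$ for some $k$. Hence $[gh^{-1},{}_kx]=1$, which proves the first assertion.

Similarly, $g\in\zeta_k(K)$ for $K=\langle g,x\rangle$ and some $k$. The quotient $K/\zeta_k(K)$ is generated by the image of $x$ and so is abelian. Thus $K$ is nilpotent. The converse is clear.
\end{proof}

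\begin{proof}[Proof of Corollary~\ref{c2}]
By Theorem~\ref{t1}, the profinite group $C_G(A)$ is the union of its closed subgroups $C_G(A)\cap\zeta_k(G)$. One of them is open in $C_G(A)$ by the Baire category theorem. Increasing $k$ to include finitely many coset representatives, we get $C_G(A)\leqslant\zeta_k(G)$. Since the action is coprime, every fixed point of $A$ in $G/\zeta_k(G)$ is the image of an element of $C_G(A)$, and so is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
It suffices to find a bound that is valid for all finite $d$-generator groups. By Lemma~\ref{l-primes} we need only consider a finite $p$-group generated by a right $n$-Engel element $g$ and $d$ further elements, provided that the bound is independent of $p$. Proposition~\ref{p-large} gives such a bound for all primes outside a finite set that depends only on $d$ and $n$.

For a prime $p$ in this set, let $F$ be the free pro-$p$ group on $y,t_1,\dots ,t_d$. Let $Q$ be its quotient by the normal closure of all the elements $[y,{}_nx]$ with $x\in F$. By Proposition~\ref{p-prop} the image of $y$ lies in $\zeta_k(Q)$ for some $k$ depending only on $d,n,p$. Our $p$-group is a homomorphic image of $Q$ with $y$ mapping to $g$, so the same $k$ works for $g$. We take $k(d,n)$ to be the largest of these finitely many bounds.

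Finally, let $g,h$ be right $n$-Engel elements of any residually finite group, and let $x$ be arbitrary. The first assertion applied to the abstract subgroup $\langle g,h,x\rangle$ shows that $[gh^{-1},{}_{k(3,n)}x]=1$.
\end{proof}

\begin{remark}
Finite generation cannot be omitted in Theorem~\ref{t1}. If $E$ is an infinite elementary abelian pro-$p$ group, then $\mathbb F_p[[E]]\rtimes E$ has trivial centre, while all elements of $\mathbb F_p[[E]]$ are right $p$-Engel.

Nor can compactness be replaced by residual finiteness. Golod \cite{gol} constructed infinite $3$-generator residually finite $p$-groups in which every $2$-generator subgroup is finite. Such a group is not nilpotent, although all its elements are right Engel.
\end{remark}

\end{document}
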